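# Stable ergodicity of all ergodic automorphisms of tori and nilmanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hirsch, Pugh and Shub asked in 1977 whether every ergodic automorphism of a torus is stably ergodic. We prove that it is: every volume-preserving $C^{1+\alpha}$ diffeomorphism sufficiently $C^1$-close to it is ergodic, and in fact Kolmogorov. There is no restriction on the center. The same holds for every affine K-system on a compact nilmanifold. We also give an affine K-system on another homogeneous space that is not stably ergodic. This example disproves a conjecture of Damjanović, Wilkinson, Wu and Xu on centralizers.

## 1. Introduction

Let $f$ be a partially hyperbolic diffeomorphism. A *leg* is a path in a stable or an unstable leaf. The *accessibility class* of a point consists of the points reachable from it by finitely many legs. A set is *saturated* if it is a union of accessibility classes. The map is *accessible* if there is only one class. It is *essentially accessible* if every measurable saturated set has zero or full volume.

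Hirsch, Pugh and Shub [HPS] asked whether an ergodic toral automorphism remains ergodic under volume-preserving perturbation. The best previous results are the following.

* Hyperbolic automorphisms are stably ergodic (Anosov [An]). So are accessible affine diffeomorphisms of compact homogeneous spaces (Pugh and Shub [PS2]). A non-hyperbolic toral automorphism is never accessible.
* F. Rodriguez Hertz [RH] treated automorphisms of $\mathbb T^d$ with two-dimensional center all of whose positive powers are irreducible. The perturbation must be $C^5$-small if $d\ge6$, and $C^{22}$-small if $d=4$.
* Argentieri and Ulliana [AU] recently removed irreducibility, for two-dimensional center and $C^{22}$-small perturbations.

The last two proofs use the structure of accessibility classes in center dimension two, together with KAM theory.

On a general compact homogeneous space, the affine maps that are stably ergodic *among affine maps* are exactly the K-systems, by work of Dani, Brezin–Shub and Starkov [Da, BS, PS3]. Damjanović, Wilkinson, Wu and Xu [DWWX] showed that they are also exactly the affine maps whose centralizer remains a Lie group under affine perturbation. They conjectured that this persists under smooth perturbation. They also raised the underlying question of whether essential accessibility is stable for affine systems [DWWX, §2.1].

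### Results

Let $N$ be a simply connected nilpotent Lie group, $\Gamma$ a lattice, and $X=\Gamma\backslash N$. An affine diffeomorphism has the form $f_0(\Gamma x)=\Gamma A(x)x_*$, where $x_*\in N$ and $A$ is an automorphism with $A\Gamma=\Gamma$. It is a K-system if and only if $A$ is ergodic on $X$. Equivalently, $A$ has no root of unity as an eigenvalue on $N/[N,N]$ [Pa].

**Theorem A.** *Let $f_0$ be an affine K-system on a compact nilmanifold, for example any ergodic automorphism of a torus. Let $0<\alpha\le1$. There is a $C^1$ neighborhood of $f_0$ in which every $C^{1+\alpha}$ diffeomorphism $f$ is essentially accessible. If $f$ also preserves volume, then it is ergodic and has the K-property.*

The first half of the proof gives a quantitative statement that needs only $C^1$ regularity. Let $\operatorname{Acc}(x;m,R)$ be the set of points reachable from $x$ by at most $m$ legs, each of length at most $R$.

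**Theorem B.** *For $f_0$ as above, there are $m$, $a$ and a neighborhood $\mathcal U$ of $f_0$ in $\operatorname{Diff}^1(X)$ with the following property. For every $f\in\mathcal U$, every $\delta<\delta_0(f)$ and every $x\in X$, the set $\operatorname{Acc}(x;m,\delta^{-a})$ is $\delta$-dense. In particular, every accessibility class of $f$ is dense.*

Theorem A and the characterization quoted above show that an affine diffeomorphism of a nilmanifold is stably ergodic if and only if it is a K-system. By [DWWX, §2.1], a dense accessibility class bounds the dimension of every Lie group in the centralizer of a smooth $f$ by $\dim E^c$. Theorem B therefore gives, on nilmanifolds, the uniform bound asked for there. We do not prove that these centralizers are Lie groups.

Some restriction on the homogeneous space is necessary.

**Theorem C.** *There is an affine K-system on a compact quotient of $\mathrm{PSL}_2(\mathbb R)\times\mathbb T$ that is a $C^\infty$ limit of volume-preserving diffeomorphisms which are not ergodic, are not essentially accessible, and have $\operatorname{Diff}_c^\infty((0,1))$ in their centralizers. In particular, Conjecture 1 of [DWWX] is false as stated.*

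### Method

We do not classify accessibility classes and do not use KAM theory.

For Theorem B, we thicken a large piece of an accessibility class by $\delta$ and lift it to $N$. Long legs push many deck translates of a cycle into one comparatively small ball. This forces the translates to span a finite-dimensional module in homology. Obstruction theory then shows that, after boundedly many thickenings, the set carries the fundamental class of a finite cover of $X$. It is therefore everything. All sizes in this argument are polynomial in $1/\delta$.

Holonomies along paths of polynomial length distort center leaves by only a small power of $1/\delta$. So at every small scale, a saturated set is almost invariant under a transitive family of affine maps. A Euclidean lemma then shows that its indicator function is essentially continuous along center leaves, which gives Theorem A.

The logarithmic drift and small polynomial distortion of long holonomies were used on tori in [RH], as was the algebraic topology of saturated sets. The idea that pushing cycles forces finiteness of homology is inspired by Bieri–Strebel and Bieri–Groves theory [BG], though we use no result from it.

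## 2. Setting and quoted results

Put $d=\dim N$. The letter $\kappa$ denotes positive constants, mostly exponents, that depend **only on $f_0$**. The letter $K$ denotes constants that may also depend on $f$ and on fixed parameters. Both may change from line to line. Thresholds such as "$\delta$ small" or "$R$ large" may depend on $f$, but never on the points considered.

### 2.1. The affine model

The lift $F_0(x)=A(x)x_*$ satisfies $F_0(xg)=F_0(x)A'(g)$, where $A'(g)=x_*^{-1}A(g)x_*$. Split the Lie algebra as $\mathfrak n=\mathfrak s\oplus\mathfrak c\oplus\mathfrak u$, according to whether the eigenvalues of $A'$ have modulus $<1$, $=1$ or $>1$. These are the Lie algebras of closed subgroups $S,C,U$, and $C$ normalizes $S$ and $U$.

Fix a left-invariant Riemannian metric for which $A'|_{\mathfrak s}$ and $A'^{-1}|_{\mathfrak u}$ are contractions. Write $|g|=d(e,g)$ and $B_r=\{|g|\le r\}$. We use three standard facts.

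**(N1)** We have $|g|\le\|\log g\|\le K(1+|g|)^\kappa$, and balls have polynomial volume growth.

**(N2)** Multiplication $U\times S\times C\to N$ is a diffeomorphism. It and its inverse are polynomial in exponential coordinates.

**(N3)** The group $H$ generated by $S\cup U$ is closed, connected and normal. There is $m_0$ such that every $g\in H$ is a product of $m_0$ elements of $S\cup U$, each of norm at most $K(1+|g|)^\kappa$.

Fact (N2) holds because the splitting is compatible with the lower central series. For the product in (N3), span each lower central quotient of $H$ by iterated commutators of elements of $S\cup U$, and remove the coordinates of $g$ one quotient at a time.

The function $d(g,H)$ is the norm of $g$ in $N/H$, so it is symmetric and subadditive. All eigenvalues of $A$ on $N/H$ have modulus one. Indeed, this is true for $A'$, and inner automorphisms act trivially on lower central quotients.

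The K-property enters the argument only through the next lemma.

**Lemma 1.** *There is $\kappa_0$, depending only on $f_0$, with the following property. Put*
$$\Sigma_\ell=\{\gamma\in\Gamma:\ |\gamma|\le \ell^{\kappa_0},\ d(\gamma,H)\le1/\ell\}.$$
*For large $\ell$, any fixed $s\in\Gamma$ is a product of at most $K\ell$ elements of $\Sigma_\ell$.*

*Proof.* An ergodic nilmanifold automorphism mixes Lipschitz functions exponentially [GS, Theorem 1.1]: correlations at time $n$ are at most $K\rho^n$ times the product of the Lipschitz norms, for some $\rho<1$. Apply this to bump functions on the balls of radius $\ell^{-2}$ about $\Gamma e$ and $\Gamma x$. For every $x\in N$ we obtain $n\le\kappa\log\ell$, elements $y,y'\in B_{\ell^{-2}}$, and $\gamma_x\in\Gamma$ with $A^n(y)=\gamma_x^{-1}xy'$. Hence
$$|x^{-1}\gamma_x|\le\ell^\kappa,\qquad d(x^{-1}\gamma_x,H)\le Kn^d\ell^{-2}\le 1/(3\ell).$$
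Choose points $e=x_0,\dots,x_j=s$, with $j\le K\ell$ and consecutive distances at most $1/(3\ell)$. At the endpoints take $\gamma_{x_0}=e$ and $\gamma_{x_j}=s$. The elements $\gamma_{x_i}^{-1}\gamma_{x_{i+1}}$ lie in $\Sigma_\ell$ for a suitable $\kappa_0$, and their product is $s$. ∎

### 2.2. Perturbations

Fix a small $C^1$ neighborhood $\mathcal U_0$ of $f_0$. Every $f\in\mathcal U_0$ has a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ with
$$\|Df|_{E^s}\|,\ \|Df^{-1}|_{E^u}\|\le\nu<1,\qquad \|Df^{\pm1}\|\le\Lambda,$$
where $\nu,\Lambda$ depend only on $f_0$. The powers of $A'|_{\mathfrak c}$ grow polynomially. So for each $\varepsilon>0$ there is a $C^1$ neighborhood $\mathcal U_\varepsilon\subset\mathcal U_0$ of $f_0$ in which
$$\|Df^n|_{E^c}\|\le Ke^{\varepsilon|n|}\qquad(n\in\mathbb Z).\tag{1}$$

Let $F$ be the lift of $f$ near $F_0$. From now on, invariant foliations are lifted to $N$. We quote three results.

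**Leaf conjugacy** ([HPS, Theorems 7.1 and 7.2], [PS1]). The center foliation of $f_0$ is smooth, hence plaque expansive. Therefore every $f\in\mathcal U_0$ is dynamically coherent, with invariant foliations $W^s,W^c,W^u,W^{cs},W^{cu}$. Moreover, there is a homeomorphism $h$ of $N$, close to the identity and commuting with $\Gamma$, such that
$$h(W^c(x))=h(x)C,\qquad h(Fx)=F_0(h(x))\,\omega(x),\tag{2}$$
where $\omega(x)\in C$ is uniformly small. After shrinking $\mathcal U_0$ and adjusting $\nu$, the maps $v\mapsto\omega(x)^{-1}A'(v)\omega(x)$ multiply $\|\log v\|$ by at most $\nu$ on $S$, and by at least $\nu^{-1}$ on $U$.

**Regularity** ([BP], [Pe]). If $f\in\mathcal U_0$ is $C^{1+\alpha}$, then $W^s$ and $W^u$ are absolutely continuous. The invariant bundles are $\theta$-Hölder, for some $\theta\in(0,\alpha]$ depending only on $f_0$ and $\alpha$.

**Ergodicity criterion.** A volume-preserving, essentially accessible, center bunched, partially hyperbolic $C^2$ diffeomorphism has the K-property [BW, Theorem 0.1]. The same holds in class $C^{1+\alpha}$ under strong center bunching ([BW], [Br, Theorem 4.1]). Given $\alpha$ and bounds on the stable and unstable rates, both bunching conditions hold once the center rates are close enough to $1$. Thus they hold in $\mathcal U_\varepsilon$ for small $\varepsilon$.

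## 3. Moving along long legs

In this section and the next, $f$ is any element of $\mathcal U_0$.

For $x,y\in N$, use (N2) to write $h(F^nx)^{-1}h(F^ny)=u_ns_nc_n$. Put $\omega_n=\omega(F^nx)$ and $\omega_n'=\omega(F^ny)$. By (2),
$$u_{n+1}=\omega_n^{-1}A'(u_n)\omega_n,\quad s_{n+1}=\omega_n^{-1}A'(s_n)\omega_n,\quad c_{n+1}=\omega_n^{-1}A'(c_n)\omega_n'.\tag{3}$$
If $y\in W^s(x)$, these coordinates stay bounded as $n\to+\infty$, which forces $u_0=e$. Together with the symmetric statement, this gives
$$h(W^s(x))\subset h(x)SC,\qquad h(W^u(x))\subset h(x)UC.\tag{4}$$

**Lemma 2.** *We have $W^s(x)\cap W^c(x)=W^u(x)\cap W^c(x)=\{x\}$. There is $r_0=r_0(f)>0$ such that, if $d(x,y)\le r_0$, there are points*
$$x'\in W^s(x),\qquad x''\in W^u(x')\cap W^c(y),$$
*with all three leaf distances at most $Kd(x,y)$. If also $h(y)\in h(x)SC$, then $x'=x''$. The same holds with stable and unstable exchanged.*

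*Proof.* Let $z\in W^s(x)\cap W^c(x)$. Then $d(F^nx,F^nz)\to0$. By (2) and uniform continuity of $h^{\pm1}$, these points are joined by center paths whose diameters tend to zero. So they eventually lie in one small center plaque and in one small stable plaque. Transversality gives $z=x$.

The points $x',x''$ are given by local product structure. If $h(y)\in h(x)SC$, then (4) gives $h(x')^{-1}h(x'')\in SC\cap UC=C$. Thus $x''\in W^u(x')\cap W^c(x')=\{x'\}$. ∎

**Lemma 3.** *For $x\in N$ and $v\in S$, the leaf $W^s(x)$ meets the center leaf $h^{-1}(h(x)vC)$ in exactly one point $P(x,v)$. This point depends continuously on $(x,v)$ and is joined to $x$ by a leg of length at most $K(2+|v|)^\kappa$. Moreover,*
$$h(P(x,v))=h(x)vc,\qquad c\in C,\quad |c|\le K\log^\kappa(2+|v|).$$
*The same holds for $v\in U$ and $W^u$.*

*Proof.* Uniqueness follows from Lemma 2. Apply (3) to $x$ and $y=h^{-1}(h(x)v)$. The leaf $F^nW^c(y)$ contains $h^{-1}(h(F^nx)s_n)$, and $\|\log s_n\|\le\nu^n\|\log v\|$. For some $n\le\kappa\log(2+|v|)+K$, this point is within $r_0$ of $F^nx$. By Lemma 2, $W^s(F^nx)$ meets $F^nW^c(y)$ at bounded stable distance from $F^nx$. Applying $F^{-n}$ gives $P(x,v)$ and the length bound $K\Lambda^n$.

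Now apply (3) to $x$ and $P(x,v)$. Here $u_0=e$, $s_0=v$, and $c_n$ is bounded. Solving the third recursion backwards expresses $c_0$ as a product of $2n+1$ elements $A'^{-j}(c')$, with $0\le j\le n$ and $c'\in C$ bounded. Thus $|c_0|\le K(1+n)^{d+1}$.

Finally, suppose $(x_i,v_i)\to(x,v)$. The legs have bounded length, so every subsequential limit of $P(x_i,v_i)$ lies in $W^s(x)\cap h^{-1}(h(x)vC)$. Uniqueness gives continuity. ∎

Put $m_1=m_0+2$.

**Lemma 4.** *Let $2\le D\le R$, and let $g\in H$ with $|g|\le R$. There is a homotopy $\Phi_t:gB_D\to N$, starting at the inclusion, such that*
$$\Phi_t(x)\in\operatorname{Acc}(x;m_1,KR^\kappa),\qquad |\Phi_1(x)|\le K(D+\log R)^\kappa .$$

*Proof.* We use the following move. Suppose $h(y)=qc$ with $q\in N$ and $c\in C$, and let $v\in S\cup U$. By Lemma 3, the path
$$t\mapsto P\big(y,\exp(t\log(c^{-1}vc))\big),\qquad 0\le t\le1,$$
runs in one stable or unstable leaf from $y$ to a point $y'$ with
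$$h(y')=(qv)(cc'),\qquad c'\in C,\quad |c'|\le K\log^\kappa(2+|v|+|c|).$$

For $x\in gB_D$, write $h(x)^{-1}g=usc_0$ as in (N2). The factors are continuous in $x$ and have norm at most $KD^\kappa$. Start with $q=h(x)$ and $c=e$, and make the moves $u$ and $s$. We reach a point whose image under $h$ is $gc_1$, with $c_1\in C$ and $|c_1|\le KD^\kappa$.

Now take $q=g$, write $g^{-1}=v_1\cdots v_{m_0}$ as in (N3), and make these $m_0$ moves. At the end $q=e$, and the $C$-factor has norm at most $K(D+\log R)^\kappa$. Concatenating the paths defines $\Phi_t$. Continuity and the bounds on the legs follow from Lemma 3 and (N1). ∎

## 4. The homological argument

All chains have coefficients in $\mathbb F_2$. In degree zero, "cycle" means a chain of augmentation zero.

Fix a smooth triangulation $\mathcal T_0$ of $X$. For small $\delta$, some iterated barycentric subdivision has mesh at most $\delta$ and at most $\delta^{-\kappa}$ simplices. Lift this subdivision to $N$. At most $K\delta^{-\kappa}(1+r)^\kappa$ of its simplices meet $B_r$.

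For a $\Gamma$-invariant set $Y\subset N$, let $Y^{(R)}$ be the union of the closed simplices that meet $\bigcup_{y\in Y}\operatorname{Acc}(y;m_1,R)$. This is a $\Gamma$-invariant subcomplex containing $Y$.

**Lemma 5.** *There is an exponent $b$, depending only on $f_0$, such that the following holds for small $\delta$. Let $D\ge1/\delta$ and $k\ge0$. Let $Y$ be $\Gamma$-invariant, and put $Y'=Y^{(D^b)}$. Then there exist*

* *a vector space $Z$ of singular $k$-cycles in $Y\cap B_{D^b}$, containing all $k$-cycles in $Y\cap B_D$;*
* *an $\mathbb F_2\Gamma$-module $M$ with $\dim M\le D^b$;*
* *a linear surjection $Z\to M$, written $z\mapsto[z]$,*

*such that for all finite families $z_i\in Z$ and $\gamma_i\in\Gamma\cap B_L$, with $L\geq 1$:*

**(a)** *if $L\le D$ and $\sum\gamma_iz_i=0$, then $\sum\gamma_i[z_i]=0$;*

**(b)** *if $\sum\gamma_i[z_i]=0$, then $\sum\gamma_iz_i$ bounds a chain in $Y'\cap B_{D^b+KL}$.*

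*Proof.* Write $z\sim_r z'$ if $z-z'$ bounds a singular chain in $Y'\cap B_r$. Then
$$z\sim_rz'\quad\Longrightarrow\quad\gamma z\sim_{r+|\gamma|}\gamma z'.\tag{5}$$
None of the bounds below depends on $b$. We choose $b$ last, so that $D^b$ exceeds all of them.

*Step 1: many translates span a small space.* Let $\ell=\lceil D^{b_0}\rceil$, where $b_0\ge1$ will be chosen shortly. Let $Z_0$ be the space of $k$-cycles in $Y\cap B_D$. Let $Z_j$ be the span of the translates of $Z_0$ by products of $j$ elements of $\Sigma_\ell$. These spaces increase, since $e\in\Sigma_\ell$.

A product $\gamma$ of $\ell$ elements of $\Sigma_\ell$ satisfies $|\gamma|\le\ell^{\kappa_0+1}$ and $d(\gamma,H)\le1$. Thus $\gamma B_D\subset gB_{D+1}$ for some $g\in H$. Apply Lemma 4 with $R=2\ell^{\kappa_0+1}$, noting that $\log R\le D$ for small $\delta$. The homotopy keeps points of $Y$ inside $Y'$, by the choice of $b$. So there is $r_1\le\ell^\kappa$ such that every element of $Z_\ell$ is $\sim_{r_1}$ to a cycle in $Y'\cap B_{D^\kappa}$.

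These cycles lie in a finite subcomplex of $Y'$, which we may assume is inside $B_{r_1}$. Counting its simplices gives
$$\dim(Z_\ell/\!\sim_{r_1})\le n:=\lfloor D^{\kappa_1}\rfloor,$$
with $\kappa_1$ **independent of $b_0$**. Choose $b_0=\kappa_1+1$, so that $\ell>n$.

*Step 2: the span stabilizes.* For some $j<\ell$, the spaces $Z_j$ and $Z_{j+1}$ have the same image modulo $\sim_{r_1}$. Put $Z=Z_j$. For $\sigma\in\Sigma_\ell$ and $z\in Z$, there is then $z'\in Z$ with $\sigma z\sim_{r_1}z'$.

Fix a finite presentation of $\Gamma$ with a symmetric generating set. Lemma 1 and (5) give $r_2$, with $r_1\le r_2\le\ell^\kappa$, such that
$$\text{for each generator }s\text{ and each }z\in Z,\text{ there is }z'\in Z\text{ with }sz\sim_{r_2}z'.\tag{6}$$

*Step 3: the module.* The subspaces $Q_r=\{z\in Z:z\sim_r0\}$ increase with $r$, and have codimension at most $n$ for $r\ge r_2$. Hence there is $r\in[r_2,r_2+nD^2]$ with $Q_r=Q_{r+D^2}$. Put $M=Z/Q_r$.

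For a generator $s$, define $s[z]=[z']$ using (6). This is well defined and linear: if $z\in Q_r$, then $z'\in Q_{r+|s|}=Q_r$. For a word $w$ of length $l$ in the generators, (5) and induction give
$$w[z]=[z']\quad\Longrightarrow\quad wz\sim_{r+Kl}z'.\tag{7}$$
If $w$ is a defining relator or $ss^{-1}$, this yields $z-z'\in Q_{r+K}=Q_r$. So $M$ is a $\Gamma$-module.

Every $\gamma_i\in\Gamma\cap B_L$ has word length at most $KL$. Choose $z_i'\in Z$ with $[z_i']=\gamma_i[z_i]$. By (7),
$$\sum\gamma_iz_i\sim_{r+KL}\sum z_i'.$$
Under the hypothesis of (a), this gives $\sum z_i'\in Q_{r+KD}=Q_r$, as required. Under the hypothesis of (b), we have $\sum z_i'\sim_r0$, and (b) follows. ∎

The next lemma is a quantitative form of the goodness of nilpotent groups in the sense of Serre.

**Lemma 6.** *Let $G$ be a finitely generated torsion-free nilpotent group of Hirsch length $d$. Let $M$ be an $\mathbb F_2G$-module of dimension at most $n$, where $n\ge2$. There is a subgroup $G'$ of index at most $n^{e(d)}$ such that restriction $H^j(G;M)\to H^j(G';M)$ is zero for all $j\ge1$. The exponent $e(d)$ depends only on $d$.*

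*Proof.* We induct on $d$, the case $d=0$ being trivial. Write $G=G_0\rtimes\langle t\rangle$, with $G_0$ of Hirsch length $d-1$. Let $G_1\le G_0$ be given by induction, and let $i$ be its index.

Let $G_2$ be generated by the $i$-th powers in $G_0$. It is characteristic in $G_0$. It lies in $G_1$, because $G_1$ is subnormal. Its index in $G_0$ is at most $i^{d-1}$, because $G_0/G_2$ has a subnormal series with $d-1$ cyclic factors, each of order dividing $i$.

Put $W=H^{j-1}(G_2;M)$. The Hochschild–Serre sequence gives exact sequences, compatible with restriction,
$$0\to H^1(\langle t^q\rangle;W)\to H^j(G_2\rtimes\langle t^q\rangle;M)\to H^j(G_2;M).$$
The same sequences, applied inductively to $G_2$, show that $\dim W\le2^{d-1}n$.

A class in $H^j(G;M)$ vanishes on $G_2$. So its restriction to $G_2\rtimes\langle t\rangle$ comes from $H^1(\langle t\rangle;W)=W/(t-1)W$. Restriction from this group to $H^1(\langle t^q\rangle;W)=W/(t^q-1)W$ is multiplication by $1+t+\dots+t^{q-1}$.

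Take $q$ a power of two with $2^{d-1}n<q\le2^dn$. Then $1+\dots+t^{q-1}=(t-1)^{q-1}$. The images of the powers of $t-1$ stabilize after at most $\dim W$ steps, so
$$(t-1)^{q-1}W=(t-1)^qW=(t^q-1)W.$$
The restriction is therefore zero, and $G'=G_2\rtimes\langle t^q\rangle$ works. ∎

**Proposition 7.** *There is $a_1$, depending only on $f_0$, such that for small $\delta$ any two points of $X$ are joined by at most $m_2=d(m_1+1)$ moves. Each move is a leg of length at most $\delta^{-a_1}$ or a jump of distance at most $\delta$.*

*Proof.* Call a quantity *polynomial* if it is at most $\delta^{-\kappa}$ for small $\delta$.

Let $\mathsf C_*$ be the simplicial chain complex of the lift of the fixed triangulation $\mathcal T_0$. Since $N$ is contractible, $\mathsf C_*$ is a free resolution of $\mathbb F_2$ over every subgroup of $\Gamma$. A subgroup of index $q$ has coset representatives of word length at most $q$. So its orbits of simplices have representatives in $B_{Kq}$, and we always choose representatives there.

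Let $x$ be a lift of the starting point in a fixed bounded fundamental domain, and put $Y_0=\Gamma x$. For $k=0,\dots,d$ we construct:

* a set $Y_k$, equal for $k\ge1$ to $Y_{k-1}^{(R_k)}$ with $R_k$ polynomial;
* a subgroup $\Gamma_k\le\Gamma$ of polynomial index;
* a $\Gamma_k$-equivariant, augmentation-preserving chain map $\phi$ from $\mathsf C_{\le k}$ to the singular chains of $Y_k$, such that $\phi(\sigma)$ lies within polynomial distance of $\sigma$.

For $k=0$, take $\Gamma_0=\Gamma$ and send each representative vertex to $x$.

Suppose the construction is done for some $k<d$. Choose representatives of the $\Gamma_k$-orbits of simplices. Choose a polynomial $D\ge1/\delta$ with two properties. First, $\phi(\partial\sigma)$ lies in $B_D$ for every representative $(k+1)$-simplex $\sigma$. Second, every $(k+1)$-face of a representative $(k+2)$-simplex is $\gamma\sigma$, for such a $\sigma$ and some $\gamma\in\Gamma_k\cap B_D$.

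Apply Lemma 5 to $Y_k$, and put $Y_{k+1}=Y_k^{(D^b)}$. Define an equivariant cochain $o:\mathsf C_{k+1}\to M$ by
$$o(\gamma\sigma)=\gamma[\phi(\partial\sigma)]\qquad(\gamma\in\Gamma_k,\ \sigma\text{ a representative}).$$
It is a cocycle, by $\phi\partial\partial=0$ and Lemma 5(a). By Lemma 6, there are a subgroup $\Gamma_{k+1}\le\Gamma_k$ of polynomial index and a $\Gamma_{k+1}$-equivariant map $\xi:\mathsf C_k\to M$ with $o=\xi\circ\partial$.

For each representative $\tau$ of a $\Gamma_{k+1}$-orbit of $k$-simplices, choose $\zeta(\tau)\in Z$ with $[\zeta(\tau)]=\xi(\tau)$. Extend $\zeta$ equivariantly under $\Gamma_{k+1}$. Put $\phi'=\phi-\zeta$ in degree $k$, and $\phi'=\phi$ in lower degrees. Since $\zeta$ takes values in cycles, $\phi'$ is still an augmentation-preserving chain map. It still moves supports by a polynomial distance.

Let $\sigma'$ represent a $\Gamma_{k+1}$-orbit of $(k+1)$-simplices. Write $\sigma'=\gamma\sigma$ and $\partial\sigma'=\sum\gamma_i\tau_i$ in terms of the chosen representatives. Here $\gamma\in\Gamma_k$ and $\gamma_i\in\Gamma_{k+1}$ have polynomial norm. Then
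$$\phi'(\partial\sigma')=\gamma\,\phi(\partial\sigma)-\sum\gamma_i\,\zeta(\tau_i).$$
The corresponding sum in $M$ is $o(\sigma')-\xi(\partial\sigma')=0$. By Lemma 5(b), this cycle bounds a chain in $Y_{k+1}$ inside a ball of polynomial radius. Define $\phi'(\sigma')$ to be that chain, and extend equivariantly. This completes the induction.

For $k=d$, compose $\phi$ with the inclusion into the singular chains of $N$. The result is an augmentation-preserving map between two free $\mathbb F_2\Gamma_d$-resolutions of $\mathbb F_2$, so it is an equivariant chain homotopy equivalence. Passing to coinvariants shows that
$$H_d(\Gamma_d\backslash Y_d;\mathbb F_2)\to H_d(\Gamma_d\backslash N;\mathbb F_2)=\mathbb F_2$$
is onto. A closed connected $d$-manifold with one point removed has $H_d=0$. Hence $Y_d=N$.

Each point of $Y_k$ is reached from $Y_{k-1}$ by at most $m_1$ legs of polynomial length and one jump. The proposition follows. ∎

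## 5. Proof of Theorem B

It remains to remove the jumps.

**Lemma 8.** *Given $a_2\ge1$, there are $\varepsilon>0$ and $a_3$ such that the following holds for $f\in\mathcal U_\varepsilon$ and small $\rho$. Suppose that $d(x,x')\le\rho$, and that $y$ is joined to $x$ by a leg of length at most $\rho^{-a_2}$. Then $\operatorname{Acc}(x';3,\rho^{-a_3})$ contains a point within $\rho^{1/2}$ of $y$.*

*Proof.* Suppose the leg is stable; the other case is symmetric. By Lemma 2, two short legs lead from $x'$ to a point $x''\in W^c(x)$ at center distance at most $K\rho$ from $x$.

Choose $n\le\kappa a_2\log(1/\rho)$ with $d(F^nx,F^ny)\le\rho$. By (1), $d(F^nx'',F^ny)\le Ke^{\varepsilon n}\rho$. For small $\varepsilon$, Lemma 2 and (4) give a point
$$w\in W^s(F^nx'')\cap W^c(F^ny),$$
with both leaf distances at most $Ke^{\varepsilon n}\rho\le1$. The point $F^{-n}w$ is joined to $x''$ by a leg of length at most $\Lambda^n\le\rho^{-a_3}$. Its distance from $y$ is at most $Ke^{2\varepsilon n}\rho$. This is at most $\rho^{1/2}$ if $\varepsilon$ is small in terms of $a_2$ and $f_0$. ∎

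Apply Lemma 8 with $a_2=2^{m_2}a_1$, and put $\rho_j=\delta^{2^{-j}}$. Let $x_0,x_1,\dots$ be a sequence of moves from Proposition 7. By induction, $x_j$ lies within $\rho_j$ of $\operatorname{Acc}(x_0;3j,\delta^{-a_3})$. For a leg, the inductive step is Lemma 8. For a jump, it is the inequality $\rho_j+\delta\le\rho_{j+1}$.

So $\operatorname{Acc}(x_0;3m_2,\delta^{-a_3})$ is $\delta^{2^{-m_2}}$-dense. This is Theorem B, with $m=3m_2$ and $a=2^{m_2}a_3$. ∎

## 6. Distortion of long holonomies

From now on $f$ is $C^{1+\alpha}$. Put $p=\dim E^c$ and $\beta=\theta/2$. If $p=0$, then $f$ is accessible by Lemma 2, so assume $p\ge1$.

Identify tangent spaces with $\mathfrak n$ by left translation. Let $\pi_x$ be the projection onto $E^c(x)$ along $E^s(x)\oplus E^u(x)$. After decreasing $r_0$, define charts
$$\chi_x:B(0,r_0)\subset E^c(x)\to W^c(x)$$
by inverting $z\mapsto\pi_x\log(x^{-1}z)$ on the local center leaf. Since $E^c$ is $\theta$-Hölder, the changes of chart and the maps $\chi_{F^{\pm1}x}^{-1}F^{\pm1}\chi_x$ are uniformly $C^{1+\theta}$.

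A stable leg from $x$ to $y$ has a *holonomy* $W^c(x)\to W^c(y)$, given by $z\mapsto W^s(z)\cap W^c(y)$. By (4) and Lemma 3 it is a homeomorphism. Unstable legs are treated in the same way. Differentiability of such maps is known [PSW, Br]. We need the following quantitative version.

**Lemma 9.** *For every $\eta\in(0,1)$ there is $\varepsilon>0$ such that the following holds for $f\in\mathcal U_\varepsilon$ of class $C^{1+\alpha}$ and large $R$. Let $g$ be the holonomy of a leg of length at most $R$, read in the charts at its endpoints. Then $g$ is $C^1$ on $B(0,R^{-\eta})$, and on this ball*
$$\|Dg(z)^{\pm1}\|\le R^\eta,\qquad\|Dg(z)-Dg(z')\|\le R^\eta|z-z'|^\beta.$$

*Proof.* Consider a stable leg from $x$ to $y$, and write $x_j=F^jx$ and $y_j=F^jy$. Let $0<r\le R^{-\eta}$, and let $n$ be least with $\nu^nR\le r^2$. Then $n\le\kappa\eta^{-1}\log(1/r)$. For small $\varepsilon$, (1) shows that $\lambda=r^{-\beta/10}$ bounds $\|DF^j|_{E^c}\|$ for all $|j|\le n$.

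Factor the holonomy as $F^{-n}\circ g_n\circ F^n$, where $g_n$ is the holonomy from $W^c(x_n)$ to $W^c(y_n)$. Follow a point of $\chi_x(B(0,r))$ through this factorization. Its forward iterates stay within center distance $K\lambda r$ of the $x_j$. By Lemma 2, $g_n$ moves it along a stable path of length at most $K\lambda r$, to a point within center distance $K\lambda r$ of $y_n$. Its backward iterates then stay within center distance $K\lambda^2r$ of the $y_j$.

The direction of that stable path is within $K(\lambda r)^\theta$ of $E^s(y_n)$, and $d(x_n,y_n)\le r^2$. So in the charts, $g_n$ differs from the linear map $\pi_{y_n}|_{E^c(x_n)}$ by at most $K(\lambda r)^{1+\theta}$. This linear map is close to an isometry.

Thus $g$ is a composition of $2n+1$ maps, each within $K(\lambda^2r)^{1+\theta}$ of a linear map at the points concerned. Every product of consecutive linear maps, and its inverse, has norm at most $K\lambda^2$. Let $L_r$ be the full product. Telescoping gives
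$$\sup_{|z|\le r}|g(z)-L_rz|\le Kn\lambda^6r^{1+2\beta}\le r^{1+\beta},\qquad\|L_r^{\pm1}\|\le r^{-\beta/4}.$$
It follows that $\|L_r-L_{r/2}\|\le Kr^\beta$. Summing over dyadic scales, $g$ is differentiable at $0$ and $\|Dg(0)-L_r\|\le Kr^\beta$. Therefore
$$\|Dg(0)^{\pm1}\|\le R^{\eta/4},\qquad |g(z)-Dg(0)z|\le K|z|^{1+\beta}\quad(|z|\le R^{-\eta}).\tag{8}$$

For $r=R^{-\eta}$ we have $n\le\kappa\log R$. So every point of $\chi_x(B(0,R^{-\eta}))$ is joined to its image by a leg of length at most $\Lambda^n\le R^{\kappa_2}$, where $\kappa_2\geq 1$. Decrease $\varepsilon$, and apply (8) to these legs with $(R^{\kappa_2},\eta/\kappa_2)$ in place of $(R,\eta)$. Changing back to the charts $\chi_x,\chi_y$, we get, for $z,z'\in B(0,R^{-\eta}/K)$,
$$\|Dg(z)^{\pm1}\|\le KR^{\eta/4},\qquad |g(z')-g(z)-Dg(z)(z'-z)|\le KR^{\eta/2}|z'-z|^{1+\beta}.$$
Compare the expansions at $z$ and $z'$ on $B(z,|z-z'|)$. This gives $\|Dg(z)-Dg(z')\|\le KR^{\eta/2}|z-z'|^\beta$ on the concentric ball of one third the radius. Running the argument with $\eta/2$ in place of $\eta$ absorbs the constants. ∎

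**Proposition 10.** *For every $\eta>0$ there is $\varepsilon>0$ such that the following holds for $f\in\mathcal U_\varepsilon$ of class $C^{1+\alpha}$. Let $E\subset N$ be saturated and $\Gamma$-invariant, let $x_0\in N$, and put $u=1_E\circ\chi_{x_0}$. For all small $r$ and all $x,y\in B(0,r_0/2)$, there is a $C^1$ embedding $g:B(x,r^{1/2})\to B(0,r_0)$ with*
$$u\circ g=u,\qquad|g(x)-y|\le r^2,\qquad\|Dg(x)^{\pm1}\|\le r^{-\eta},\qquad\sup_z\|Dg(z)-Dg(x)\|\le r^{\beta/4}.$$

*Proof.* Apply Theorem B with $\delta=r^3$, and then Lemma 2. We obtain a path from $\chi_{x_0}(x)$ with at most $m+2$ legs, each of length at most $R=r^{-3a}$. For some $\gamma\in\Gamma$, it ends on the center leaf of $\gamma\chi_{x_0}(y)$, within center distance $Kr^3$ of that point.

Let $g$ be the composition of the holonomies of these legs, followed by $\gamma^{-1}$, read in the chart $\chi_{x_0}$. It preserves $u$ and satisfies $|g(x)-y|\le r^2$.

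Apply Lemma 9 with a parameter $\eta'$. Since $m$ depends only on $f_0$, the chain rule shows that $g$ is $C^1$ on $B(x,R^{-\kappa\eta'})$. It also bounds $\|Dg^{\pm1}\|$ and the $\beta$-Hölder constant of $Dg$ there by $R^{\kappa\eta'}$. Choose $\eta'$ with $3a\kappa\eta'\le\min(\eta,\beta/4)$. ∎

## 7. Functions with a transitive family of approximate symmetries

The next lemma does not involve the dynamics.

**Lemma 11.** *Let $p\ge1$ and $k=p^3+p+1$. There is $J=J(p)$ with the following property. Let $\lambda\ge2$ and $0<\tau\le\lambda^{-J}$, and let $v:\mathbb R^p\to[0,1]$ be measurable. Suppose that for every $y\in B(0,3)$ there is an affine map $g_y$ with $g_y(0)=y$, $\|Dg_y^{\pm1}\|\le\lambda$, and*
$$\Big|\int(v\circ g_y-v)\psi\Big|\le\tau^k\|\psi\|_{C^1}\qquad\text{for all }\psi\in C_c^\infty(B(0,10\lambda)).$$
*Then, for $1\le j\le p$,*
$$\Big|\int v\,\partial_j\psi\Big|\le\lambda^J\tau\|\psi\|_{C^k}\qquad\text{for all }\psi\in C_c^\infty(B(0,1)).$$

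*Proof.* Write $\lesssim$ for inequality up to a power of $\lambda$ depending only on $p$. Since $\lambda\ge2$, this absorbs constants depending on $p$. By taking $J$ large we may assume that $\tau$ is small in terms of $p$.

For $y,y'\in B(0,3)$, the substitution $z=g_y(w)$ gives
$$\Big|\int(v\circ g_{y'}g_y^{-1}-v)\psi\Big|\lesssim\tau^k\|\psi\|_{C^1}\qquad(\psi\in C_c^\infty(B(0,7))).\tag{9}$$

*Step 1: symmetries near the identity.* Partition the matrices of norm at most $\lambda$ into $Q\lesssim\tau^{-p^2}$ sets of diameter at most $\tau/\lambda$. Put $q=pQ+1$. Color each point $y$ of the grid $(\tau/q)\{1,\dots,q\}^p$ by the set containing $Dg_y$.

Some color class has more than $pq^{p-1}$ points. For each $i$, at most $q^{p-1}$ of its points are alone in the class on their line parallel to the basis vector $e_i$. So the class contains a point $y$ and points $y_i=y+t_ie_i$, for $1\le i\le p$, with $\tau/q\le|t_i|\le\tau$.

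The map $T_i=g_{y_i}g_y^{-1}$ sends $y$ to $y_i$ and satisfies $\|DT_i-I\|\le\tau$. It is the time-one map of the affine vector field
$$V_i(z)=w_i+E_i(z-y),\qquad E_i=\log DT_i,\qquad w_i=\Big(\int_0^1e^{tE_i}dt\Big)^{-1}t_ie_i.$$
The coefficients of $V_i$ are $O(\tau)$, and $w_i=t_i(e_i+O(\tau))$. So the polynomial $\Delta=\det(V_1,\dots,V_p)$, of degree at most $p$, satisfies
$$|\Delta(y)|\ge\tfrac12(\tau/q)^p\gtrsim\tau^{p^3+p}=\tau^{k-1}.\tag{10}$$

*Step 2: each $V_i$ almost annihilates $v$.* Let $\psi\in C_c^\infty(B(0,2))$. Let $\psi_t$ be its push-forward, as a density, by the flow of $V_i$. Thus $\partial_t\psi_t=-\operatorname{div}(\psi_tV_i)$, and $\psi_t$ is supported in $B(0,3)$ for $0\le t\le k$.

Put $I(t)=\int v\psi_t$. Then $|I^{(k)}|\lesssim\tau^k\|\psi\|_{C^k}$ on $[0,k]$. By (9), for $l=0,\dots,k-1$,
$$|I(l+1)-I(l)|=\Big|\int(v\circ T_i-v)\psi_l\Big|\lesssim\tau^k\|\psi\|_{C^1}.$$
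So the Taylor polynomial of degree $k-1$ of $I-I(0)$ at $0$ is $\lesssim\tau^k\|\psi\|_{C^k}$ at the $k$ points $0,\dots,k-1$. By Lagrange interpolation, its coefficients obey the same bound. For the linear coefficient this says
$$\Big|\int v\operatorname{div}(\psi V_i)\Big|\lesssim\tau^k\|\psi\|_{C^k}.\tag{11}$$

*Step 3: the gradient is small on one ball.* Let $\mu$ be the maximum of $|\Delta|$ on the closed unit ball, attained at $y_*$. By (10), $\mu\gtrsim\tau^{k-1}$. All norms on polynomials of degree at most $p$ are equivalent. So there is $\rho=\rho(p)\in(0,1)$ such that on $B_*=B(y_*,\rho)$ we have $|\Delta|\ge\mu/2$ and $\|1/\Delta\|_{C^k}\lesssim1/\mu$.

By Cramer's rule, $e_j=\sum_i(\Delta_{ij}/\Delta)V_i$ on $B_*$, where the cofactors $\Delta_{ij}$ are polynomials with bounded coefficients. Apply (11) to $\psi\Delta_{ij}/\Delta$ and sum over $i$. This gives
$$\Big|\int v\,\partial_j\psi\Big|\lesssim\tau\|\psi\|_{C^k}\qquad(\psi\in C_c^\infty(B_*)).\tag{12}$$

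*Step 4: transport.* For $|y'|\le1$, the map $T=g_{y_*}g_{y'}^{-1}$ sends $B(y',\rho\lambda^{-2})$ into $B_*$. Let $\psi$ be supported in this small ball. By (9), up to an error $\lesssim\tau^k\|\psi\|_{C^2}$, the integral $\int v\,\partial_j\psi$ equals
$$\int(v\circ T)\,\partial_j\psi=|\det DT|^{-1}\int v\;(DT\,e_j)\cdot\nabla(\psi\circ T^{-1}).$$
This is $\lesssim\tau\|\psi\|_{C^k}$ by (12). A partition of unity at scale $\rho\lambda^{-2}$ finishes the proof. ∎

## 8. Proof of Theorem A

Let $k$ and $J$ be as in Lemma 11. Choose $\eta>0$ small in terms of $p$ and $\beta$, as required below. Take $f$ in the neighborhood given by Proposition 10, shrunk so that the bunching conditions hold.

It suffices to consider Borel saturated sets. Indeed, a measurable saturated set of intermediate volume contains a compact set of positive volume. The saturation of that compact set is $\sigma$-compact and also has intermediate volume. So let $E\subset N$ be the lift of a Borel saturated set, and fix $x_0\in N$.

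*The set is trivial on a center plaque.* Let $u=1_E\circ\chi_{x_0}$, extended by zero to $E^c(x_0)\cong\mathbb R^p$. For $x\in B(0,r_0/4)$ and small $r$, put
$$v(z)=u(x+rz),\qquad\lambda=r^{-\eta},\qquad\tau=r^{\beta/(8k)}.$$
For $y\in B(0,3)$, take $g$ from Proposition 10 for the pair $x$, $x+ry$. Define
$$g_y(z)=y+Dg(x)z,\qquad\Theta(z)=g_y^{-1}\Big(\frac{g(x+rz)-x}{r}\Big).$$
On $B(0,11\lambda)$, the map $\Theta$ is an embedding at $C^1$ distance at most $K\lambda^2r^{\beta/4}$ from the identity. Its image therefore contains $B(0,10\lambda)$. Also $(v\circ g_y)\circ\Theta=v$. For $\psi\in C_c^\infty(B(0,10\lambda))$, a change of variables gives
$$\Big|\int(v\circ g_y-v)\psi\Big|=\Big|\int_{B(0,11\lambda)} v\,\big((\psi\circ\Theta)\det D\Theta-\psi\big)\Big|\le K\lambda^{p+2}r^{\beta/4}\|\psi\|_{C^1}.$$
For small $\eta$, this is at most $\tau^k\|\psi\|_{C^1}$, and $\lambda^J\le\tau^{-1/2}$. With $\sigma=\beta/(16k)$, Lemma 11 gives
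$$\Big|\int u(x+rz)\,\partial_j\psi(z)\,dz\Big|\le r^\sigma\|\psi\|_{C^k}\qquad(\psi\in C_c^\infty(B(0,1))),\tag{13}$$
uniformly in $x$, for all small $r$.

Fix $\varphi\in C_c^\infty(B(0,1))$ with integral one, and put $u_r(x)=\int u(x+rz)\varphi(z)\,dz$. By (13),
$$|\partial_ru_r(x)|=\frac1r\Big|\int u(x+rz)\operatorname{div}(z\varphi(z))\,dz\Big|\le Kr^{\sigma-1}.$$
This is integrable at $r=0$. So $u_r$ converges uniformly on $B(0,r_0/4)$ to a continuous function, which equals $u$ almost everywhere. Since $u$ takes only the values $0$ and $1$, that function is constant. Thus $E$ or its complement is null in a center plaque about $x_0$.

*The set is trivial near $x_0$.* Say that $E$ is null in the plaque. Cover its intersection with a smaller plaque by center balls of radii $t_i$, with $\sum t_i^p$ arbitrarily small.

Lemma 9, with $R$ fixed, shows that local stable holonomies between center leaves are uniformly Lipschitz. So the local stable saturation of the $i$-th ball lies within distance $Kt_i$, inside $W^{cs}(x_0)$, of a stable disc of bounded size. Its volume in $W^{cs}(x_0)$ is therefore at most $Kt_i^p$. Since $E$ is saturated, it is null in a neighborhood of $x_0$ in $W^{cs}(x_0)$.

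This leaf is a $C^1$ transversal to $W^u$. Absolute continuity of $W^u$ and saturation now show that $E$ is null in a neighborhood of $x_0$ in $N$. No absolute continuity of the center foliation is used.

*Conclusion.* Every point has a neighborhood in which $E$ is null or conull. By connectedness, $E$ is null or conull. So $f$ is essentially accessible. If $f$ preserves volume, the criterion in §2.2 gives ergodicity and the K-property. ∎

## 9. Proof of Theorem C

Circle extensions of a flow defined by a first cohomology class are a classical source of unstable ergodicity. The point here is that they can be affine.

Let $G_0=\mathrm{PSL}_2(\mathbb R)$, let $\Gamma_0<G_0$ be a cocompact surface group, and let $\chi:\Gamma_0\to\mathbb Z$ be a surjective homomorphism. For $t\in\mathbb R$,
$$\Gamma_t=\{(\gamma,t\chi(\gamma)):\gamma\in\Gamma_0\}$$
is a cocompact lattice in $G=G_0\times\mathbb T$. Fix a nontrivial diagonal element $g_*\in G_0$. Let $f_t$ be right translation by $(g_*,0)$ on $X_t=\Gamma_t\backslash G$.

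The subgroup generated by the stable and unstable subgroups is $H=G_0\times\{0\}$. For irrational $t$, the set $\Gamma_tH$ is dense in $G$. By Dani's criterion ([Da]; see [DWWX, §1]), $f_t$ is then a K-system.

Now let $t=j/q$ be rational. The map $(g,s)\mapsto qs\in\mathbb T$ descends to $X_t$. It is $f_t$-invariant and constant on accessibility classes. So $f_t$ is neither ergodic nor essentially accessible. Moreover, every circle diffeomorphism $\psi$ commuting with rotation by $1/q$ gives a diffeomorphism $(g,s)\mapsto(g,\psi(s))$ of $X_t$ commuting with $f_t$. The centralizer therefore contains $\operatorname{Diff}_c^\infty((0,1/q))$.

It remains to place these maps on one manifold. A partition of unity gives a smooth function $w:G_0\to\mathbb R$ with $w(\gamma g)=w(g)+\chi(\gamma)$. The formula
$$(g,s)\mapsto(\Gamma_0g,\ s-t\,w(g))$$
defines a volume-preserving diffeomorphism $X_t\to(\Gamma_0\backslash G_0)\times\mathbb T$. It conjugates $f_t$ to
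$$(\Gamma_0g,s)\mapsto\big(\Gamma_0gg_*,\ s-t\,(w(gg_*)-w(g))\big).$$
This family depends smoothly on $t$. Approximating an irrational $t$ by rationals proves the theorem. ∎
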